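\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sha}{\mathcal{A}}
\newcommand{\shc}{\mathcal{C}}
\newcommand{\shh}{\mathcal{H}}
\newcommand{\shl}{\mathcal{L}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shs}{\mathcal{S}}
\newcommand{\shw}{\mathcal{W}}
\newcommand{\shz}{\mathcal{Z}}
\newcommand{\stke}{\mathsf{E}}
\DeclareMathOperator{\ad}{ad}
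\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{On quantizations of contact schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kashiwara attached to every complex contact manifold a canonical algebroid stack of microdifferential operators. We show that, at the level of formal symbols, this quantization needs no denominator other than $2$. It exists, functorially, on every smooth contact scheme over every base on which $2$ is invertible, and functoriality fails in characteristic $2$. Likewise, every exact symplectic scheme over such a base has a canonical deformation quantization, which is a star product in the affine case. We then show that the algebroid is a crystal. In particular, the quantization of a contact variety over a perfect field of odd characteristic lifts canonically to the truncated Witt vectors, whether or not the variety does.
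\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the quantization of contact structures over an arbitrary base, and in particular over rings of arithmetic type.

To be precise, let $Y$ be a smooth scheme over a scheme $S$, endowed with a surjection $\alpha\colon\Theta_{Y/S}\to\shl$ onto a line bundle whose Levi form is non-degenerate. The graded algebra $\O_Y^{hom}=\bigoplus_{m\in\Z}\shl^{\otimes m}$ then carries a Poisson bracket of degree $-1$. A quantization algebra is a complete filtered algebra having this Poisson algebra as its graded. The model is the algebra $\E$ of formal microdifferential operators of~\cite{SKK}. Since local quantizations need not glue, one also allows algebroid stacks.

Over $\C$ the picture is well understood. Kashiwara~\cite{Kas} constructed a canonical quantization of every complex contact manifold. Polesello~\cite{Pol}, extending work of Boutet de Monvel~\cite{BdM}, classified all quantization algebroids and gave a criterion for them to come from algebras. For symplectic and Poisson structures in characteristic zero there are the existence theorems of~\cite{DL,Fed,Kon,PS,BK04,Yek}. All these constructions divide by arbitrary integers, through exponentials or the Poincar\'e lemma. Even when the data are defined over $\Z$, they do not produce an object which can be reduced modulo a prime.

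In odd characteristic there is a separate theory, based on the Frobenius morphism. Bezrukavnikov and Kaledin~\cite{BK08} quantized symplectic varieties with a restricted structure, for instance exact ones, under cohomological assumptions. Bogdanova, Kubrak, Mundinger and Vologodsky~\cite{BKMV} obtained a canonical sheaf of categories without such assumptions. Neither theory covers bases such as $\Z/p^2$, $\Z_p$ or $\Z[1/N]$, and it is natural to ask whether there is a single quantization defined over the integers.

In this paper we show that there is one over $\Z[1/2]$. \emph{Every contact scheme over a base on which $2$ is invertible has a canonical quantization algebroid. It is compatible with base change and with \'etale contact transformations, and over $\C$ it is the formal version of Kashiwara's} (Theorem~\ref{th:main}). No such functorial quantization exists in characteristic $2$ (Proposition~\ref{pr:two}). The same proof quantizes every exact symplectic scheme. In particular, \emph{a smooth algebra with an exact symplectic form, over any ring containing $1/2$, admits a star product} (Theorem~\ref{th:sympl}).

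We also prove that \emph{the algebroid, once its filtration is forgotten, is a crystal}: it depends only on the reduction of $Y$ modulo any ideal with nilpotent divided powers, and it can be built from that reduction alone (Theorem~\ref{th:crystal}). This is the analogue, for contact schemes, of the crystalline nature of modules with integrable connection~\cite{BO}.

Two facts make the construction possible. First, the formal Darboux theorem for contact forms and the passage to generating functions involve no integration. Second, the formal stationary phase expansion has no odd denominators. The second fact shows that the $2$-cocycle which measures the failure of quantized contact transformations to compose is integral.

The calculus of generating functions is the formal version of H\"ormander's~\cite{Hor}; see also~\cite{NT}. Perturbative integrals over a ring were studied, through twisted de Rham cohomology, by Schwarz and Shapiro~\cite{SS}. We pass from generic transformations to arbitrary ones as in Weil's treatment of birational group laws. We globalize by Gelfand--Kazhdan formal geometry, as in~\cite{BK04,BK08}, with Grothendieck's stratifications~\cite{Gro} in place of flat connections. For $p$-adic microdifferential operators on cotangent bundles, see~\cite{Abe}.

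Let us also say what is not done here. Our symbols are formal, so we do not recover the extension to non-formal values of $\hbar$ found in~\cite{BKMV} in characteristic $p$. We do not treat non-exact symplectic forms, and we do not classify quantizations over a general base.

\medskip

The plan is the following. Section~\ref{se:contact} treats Darboux frames and generating functions. In Section~\ref{se:micro} we quantize the transformations which have a generating function. Section~\ref{se:int} proves the integrality of the cocycle (Theorem~\ref{th:cocycle}). In Section~\ref{se:alg} we construct the algebroid. Section~\ref{se:crys} is devoted to liftings and to characteristic $p$.

\medskip
\noindent
{\bf Notation and conventions}
Except in Section~\ref{sse:two}, a \emph{ring} is a commutative $\Z[1/2]$-algebra and schemes are over $\Z[1/2]$. \emph{Torsion-free} means flat over $\Z$. Filtrations are increasing and exhaustive. We write $\ad(P)$ for $A\mapsto PAP^{-1}$, $\langle y,\eta\rangle$ for $\sum y_i\eta_i$, and $\psi_x,\psi_\xi$ for families of partial derivatives. Differential operators are understood in Grothendieck's sense. For a sheaf of algebras $\sha$, we denote by $\sha^+$ the associated algebroid. Stacks are taken for the Zariski topology.

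\section{Contact schemes}\label{se:contact}

We begin with the part of formal contact geometry which is valid over any ring.

\subsection{Contact structures and Darboux frames}

\begin{definition}
A contact $S$-scheme is a smooth $S$-scheme $Y$ of relative dimension $2n+1$ with a surjection $\alpha\colon\Theta_{Y/S}\to\shl$ onto a line bundle, such that the form $(v,w)\mapsto\alpha([v,w])$ on $\shh=\ker\alpha$ is a perfect pairing. A morphism of contact schemes $Y'/S'\to Y/S$ consists of a morphism $S'\to S$ and an \'etale $S'$-morphism $Y'\to Y\times_SS'$ preserving $\shh$.
\end{definition}

As over $\C$, the form $\alpha$ defines a homogeneous $1$-form $\tilde\alpha$ on the relative spectrum of $\O_Y^{hom}$. The form $d\tilde\alpha$ is symplectic, and gives the Poisson bracket. The \emph{standard} contact scheme is $\mathbb A^{2n+1}_S$, with coordinates $x=(x_0,\dots,x_n)$, $u=(u_1,\dots,u_n)$ and form
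$$
\alpha_0=dx_0+\textstyle\sum_{j\geq1}u_jdx_j .
$$
Denoting by $\tau$ the generator of $\shl$ and setting $\xi_0=\tau$, $\xi_j=\tau u_j$, we have $\tilde\alpha_0=\langle\xi,dx\rangle$.

For a ring $R$, set
$$
\sO(R)=\bigoplus_{m\in\Z}\sO_m(R),\qquad \sO_m(R)=R[[x,u]]\,\tau^m ,
$$
with the $(x,u)$-adic topology on each $\sO_m(R)$. A family $(y,\eta)$ with $y_i\in\sO_0(R)$ and $\eta_i\in\sO_1(R)$ is a \emph{coordinate system} if it is the image of $(x,\xi)$ by a graded topological $R$-algebra automorphism, written $F\mapsto F(y,\eta)$. This means that $\eta_0$ is invertible, that the $y_i$ and the $\eta_j/\eta_0$ ($j\geq 1$) have nilpotent constant terms, and that the Jacobian is invertible.

Let $G(R)$ be the group of those automorphisms which preserve $\langle\xi,dx\rangle$. Let $G_0(R)$ be the subgroup where the above constant terms vanish. The functor $G_0$ is an affine group scheme; write $G_0=\Spec B$. It contains $\Sp_{2n}$, acting linearly on $(x_j,u_j)_{j\geq1}$ and fixing $\tau$ and $x_0+\frac12\sum x_ju_j$.

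For a family $c=(a_0,\dots,a_n,b_1,\dots,b_n)$ in $R$, define the \emph{translation} $t_c$ by
\begin{equation}\label{eq:transl}
x_0\mapsto x_0+a_0-\textstyle\sum b_jx_j,\quad x_j\mapsto x_j+a_j,\quad u_j\mapsto u_j+b_j,\quad\tau\mapsto\tau .
\end{equation}
The translations with $c$ nilpotent form a subgroup of $G(R)$, and every $g\in G(R)$ is uniquely of the form $g_0t_c$ with $g_0\in G_0(R)$. Hence
\begin{equation}\label{eq:ind}
G=\varinjlim\nolimits_N\Spec B_N,\qquad B_N=B[c]/(c)^N .
\end{equation}

Let $Y$ be a contact $S$-scheme and $z\in Y(R)$. Denote by $\widehat\O_z$ the degreewise completion of $\O^{hom}_{Y\times_S\Spec R}$ along the section defined by $z$. Two points over the same point of $S(R)$ which agree modulo a nilpotent ideal give the same algebra $\widehat\O_z$.

A \emph{frame} at $z$ is a graded topological $R$-algebra isomorphism $f\colon\sO(R)\to\widehat\O_z$ carrying $\langle\xi,dx\rangle$ to $\tilde\alpha$. It is \emph{centered} if it carries $(x,u)$ to the ideal of the section. Frames can be pushed along ring morphisms, and $f^{-1}f'\in G(R)$ for any two frames at $z$.

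Call an open subset $U\subset Y$ \emph{small} if it is affine, lies over an affine open subset of $S$, and if on $U$ the bundle $\shl$ is trivial and $\shh$ has a symplectic basis. Small open subsets form a basis of the topology.

\begin{proposition}\label{pr:Darboux}
If $U=\Spec R$ is small, there is a centered frame at the tautological point of $U(R)$.
\end{proposition}

\begin{proof}
Trivialize $\shl$. Choose formal coordinates $(x,u)$ along the section such that, at the origin, $\alpha=dx_0$ and $d\alpha=\sum du_j\wedge dx_j$ on $\shh$. In this proof, give $x_0$ weight $2$ and the other coordinates weight $1$.

The weight $2$ part of $\alpha$ differs from $\alpha_0$ by a closed form with linear coefficients. As $2$ is invertible, this is the differential of a quadratic form, which we absorb in $x_0$.

Suppose now that $\alpha=\alpha_0+\beta$ modulo higher weights, with $\beta$ of weight $k\geq3$. We may write
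$$
\beta=h\,\alpha_0+i_vd\alpha_0,\qquad i_v\alpha_0=0,
$$
where the function $h$ and the vector field $v$ have weight $k-2$. Then $L_v\alpha_0=i_vd\alpha_0$. Substitute $w-v(w)$ for each coordinate $w$, and multiply by $1-h$. This removes $\beta$ and otherwise changes only terms of weight $>k$.

The process converges. In the limit coordinates, $\alpha$ is $\alpha_0$ times a generator of the completion of $\shl$, and we send $\tau$ to this generator.
\end{proof}

\subsection{Generating functions}

Let $\Omega(R)$ be the set of $g\in G(R)$ such that $(x,g\xi)$ is a coordinate system. This says that the constant term of $\det(\partial(g\xi)/\partial\xi)$ is invertible. The set $\Omega(R)$ contains the translations.

A \emph{phase} is an element $\psi\in\sO_1(R)$ such that $(x,\psi_x)$ and $(\psi_\xi,\xi)$ are coordinate systems. Then $\delta_\psi=\det(\psi_{x_i\xi_j})$ is a unit of $\sO_0(R)$.

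\begin{lemma}\label{le:phase}
There is a natural bijection between $\Omega(R)$ and the set of phases, characterized by
\begin{equation}\label{eq:gen}
\xi=\psi_x(x,g\xi),\qquad gx=\psi_\xi(x,g\xi),\qquad \psi(x,g\xi)=\langle gx,g\xi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Given $g$, put $(y,\eta)=(gx,g\xi)$ and define $\psi$ by the third equality. As $\langle\eta,dy\rangle=\langle\xi,dx\rangle$, we get $d\psi(x,\eta)=\langle\xi,dx\rangle+\langle y,d\eta\rangle$. This gives the first two equalities, and shows that $\psi$ is a phase.

Conversely, given $\psi$, the first two equalities define a coordinate system $(y,\eta)$. The third one is Euler's identity, and its differential gives $\langle\eta,dy\rangle=\langle\xi,dx\rangle$.
\end{proof}

\begin{lemma}\label{le:generic}
\begin{itemize}
\item[(i)] For $g_1,\dots,g_r\in G(R)$, there are a faithfully flat extension $R\to R'$ and $h\in\Sp_{2n}(R')$ such that $h$, $h^{-1}$ and all the $g_ih$ lie in $\Omega(R')$.
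\item[(ii)] The ring $B$ is torsion-free. Hence so are the rings $B_N$ and their tensor products.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Over a field, $g$ acts by a symplectic similitude on the cotangent space at the origin modulo $dx_0$. It lies in $\Omega$ if and only if it moves the Lagrangian subspace spanned by the $du_j$ to one transversal to the span of the $dx_j$. So each of the required conditions on $h$ defines a principal open subset of $\Sp_{2n,R}$ which meets every fiber over $\Spec R$. The fibers being irreducible, the intersection $\Spec R'$ of these open subsets is faithfully flat over $\Spec R$.

(ii) Apply this construction to the universal element $g\in G_0(B)$. The map $(h,g)\mapsto(h,gh)$ identifies $\Spec R'$ with an open subset of $\Sp_{2n}\times(\Omega\cap G_0)$. By Lemma~\ref{le:phase}, $\Omega\cap G_0$ is an open subset of the affine space of series $\psi/\tau\in Rx_0+(x,u)^2$. So $R'$ is torsion-free, and it contains $B$.
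\end{proof}

\section{Microdifferential operators over a ring}\label{se:micro}

In this section we attach to each phase an automorphism of the local model.

\subsection{The algebra $\E(R)$}

Let $\shs(R)=R[[x,u]]((\tau^{-1}))$ be the commutative algebra of formal symbols. It is filtered by $F_m=\prod_{j\leq m}\sO_j(R)$, and each $F_m$ has the product topology. Continuity will always mean continuity on each $F_m$. Let $\E(R)$ be the same filtered module with the Leibniz product
\begin{equation}\label{eq:Leibniz}
AA'=\sum_{\beta\in\mathbb N^{n+1}}\frac{\partial_\xi^\beta A}{\beta!}\;\partial_x^\beta A' .
\end{equation}
This makes sense because the operators $\partial_\xi^\beta/\beta!$ are defined over $\Z$. The principal symbol $\sigma$ identifies $\Gr\E(R)$ with the Poisson algebra $\sO(R)$. The Weyl algebra on $x,\xi$, localized at $\tau$, is dense in $\E(R)$. We set $\E_1(R)=1+F_{-1}$.

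A central element is killed by all $\partial_{x_i}$ and $\partial_{\xi_i}$. Hence
\begin{equation}\label{eq:center}
\text{if $R$ is torsion-free, the center of $\E(R)$ is $R$,}
\end{equation}
and in that case $\ad$ is injective on $\E_1(R)$.

To check convergence, give $x_i$ and $u_j$ weight $1$, and $\tau^{-1}$ weight $2$. The weight filtration defines the topology of each $F_m$. The operator $\partial_{x_i}$ lowers weights by $1$ and $\partial_{\xi_i}$ raises them by at least $1$, so the product~\eqref{eq:Leibniz} respects this filtration.

A \emph{quantized contact transformation} above $g\in G(R)$ is a continuous filtered $R$-algebra automorphism $\Phi$ of $\E(R)$ with $\Gr\Phi=g$. Giving $\Phi$ amounts to giving operators $\Phi(x_i)\in F_0$ and $\Phi(\xi_i)\in F_1$, with symbols $gx_i$ and $g\xi_i$, which satisfy the Weyl relations. Indeed, the images of $x_i$ and $u_j$ are then nilpotent scalars plus terms of positive weight, so that substitution converges. Therefore quantized contact transformations can be pushed along ring morphisms, and they satisfy faithfully flat descent.

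\subsection{The transformation defined by a phase}

Let $g\in\Omega(R)$ have phase $\psi$. Define operators on $\shs(R)$ by
\begin{equation}\label{eq:bimod}
\begin{aligned}
x_i\cdot b&=x_ib,&\qquad \xi_i\cdot b&=(\psi_{x_i}+\partial_{x_i})b,\\
b\cdot\xi_i&=\xi_ib,&\qquad b\cdot x_i&=(\psi_{\xi_i}+\partial_{\xi_i})b .
\end{aligned}
\end{equation}
They give commuting left and right actions of the Weyl algebra, in which $\tau$ is invertible. On both sides, $x_i$ and $u_j$ act by a nilpotent scalar plus an operator which preserves the order and raises the weight. So both actions extend continuously to $\E(R)$. Denote the resulting bimodule by $\shm_\psi$. One should think of $b\in\shm_\psi$ as the Fourier integral operator with phase $\psi$ and amplitude $b$. For $\psi=\langle x,\xi\rangle$ we get the bimodule $\E(R)$.

The binomial series for the square root has coefficients in $\Z[1/2]$, so we may set
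$$
a_\psi=\bigl(\delta_\psi/\delta_\psi(0)\bigr)^{1/2}\in\sO_0(R).
$$
The maps $A\mapsto A\cdot a_\psi$ and $A\mapsto a_\psi\cdot A$ induce on graded modules the isomorphisms $F\mapsto F(x,\psi_x)a_\psi$ and $F\mapsto F(\psi_\xi,\xi)a_\psi$. Hence they are filtered homeomorphisms. By~\eqref{eq:gen}, the rule
\begin{equation}\label{eq:Phi}
\Phi_g^\circ(A)\cdot a_\psi=a_\psi\cdot A
\end{equation}
defines a quantized contact transformation $\Phi^\circ_g$ above $g$, naturally in $R$. A translation $t$ comes from an affine change of the variables $x$. In this case $a_\psi=1$, and $\Phi_t^\circ$ is the substitution~\eqref{eq:transl} in total symbols.

The subprincipal symbol of $A=\sum_{j\leq m}A_j\in F_m$ is
$$
\sigma'(A)=A_{m-1}-\tfrac12\textstyle\sum_i\partial_{x_i}\partial_{\xi_i}A_m .
$$
It satisfies the classical rules
\begin{equation}\label{eq:sub}
\begin{aligned}
\sigma'(AA')&=\sigma'(A)\sigma(A')+\sigma(A)\sigma'(A')+\tfrac12\{\sigma(A),\sigma(A')\},\\
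\sigma'([A,A'])&=\{\sigma'(A),\sigma(A')\}+\{\sigma(A),\sigma'(A')\}.
\end{aligned}
\end{equation}

\begin{lemma}\label{le:transport}
Let $R$ be a $\Q$-algebra and let $g\in\Omega(R)$ have phase $\psi$.
\begin{itemize}
\item[(i)] One has $\sigma'\circ\Phi^\circ_g=g\circ\sigma'$.
\item[(ii)] Let $D$ be a derivation of $R$, acting on coefficients, and let $a\in\sO_0(R)$ satisfy $a^2=\delta_\psi$. If $A\in F_1$ is defined by $A\cdot a=(D\psi)a+Da$, then $\sigma'(A)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard $\xi$ as a parameter and set
$$
\nu=\delta_\psi\,dx_0\wedge\dots\wedge dx_n=d\psi_{\xi_0}\wedge\dots\wedge d\psi_{\xi_n}.
$$
Let $A\in F_m$ have principal symbol $F$, and put $v=\sum F_{\xi_j}(x,\psi_x)\partial_{x_j}$. If $a^2$ is an invertible constant times $\delta_\psi$, the first two terms of the WKB expansion read
\begin{equation}\label{eq:WKB}
A\cdot a\equiv\Bigl(F(x,\psi_x)+\sigma'(A)(x,\psi_x)+\frac{L_v\nu}{2\nu}\Bigr)a \pmod{F_{m-2}}.
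\end{equation}
Note also that $v(\psi_{\xi_k})=\partial_{\xi_k}\bigl(F(x,\psi_x)\bigr)$.

(i) For $A=\Phi_g^\circ(\xi_i)$ we have $A\cdot a_\psi=\xi_ia_\psi$. So the functions $v(\psi_{\xi_k})$ are constant, $L_v\nu=0$, and $\sigma'(A)=0$. Exchanging the roles of $x$ and $\xi$, and of left and right, gives $\sigma'((\Phi_g^\circ)^{-1}x_i)=0$. By~\eqref{eq:sub}, the difference $\sigma'\circ\Phi^\circ_g-g\circ\sigma'$ factors through a continuous derivation of $\sO(R)$ along $g$. It vanishes on the coordinate system $(g^{-1}x,\xi)$, hence it is zero.

(ii) Here $F(x,\psi_x)=D\psi$. So $v(\psi_{\xi_k})=D\psi_{\xi_k}$ and $L_v\nu=D\nu$. As $D\nu/2\nu=Da/a$, the claim follows from~\eqref{eq:WKB}.
\end{proof}

\section{Integrality of quantized contact transformations}\label{se:int}

Over $\Q$, two quantized contact transformations above $g$ which preserve subprincipal symbols differ by $\ad(P)$, with $P\in\E_1$. The operator $P$ is found by integrating closed forms, and it may have denominators even if both transformations have none. We show that this does not happen for products of the $\Phi_g^\circ$.

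\subsection{Stationary phase}

\begin{lemma}\label{le:Wick}
Let $K$ be a torsion-free ring and $w=(w_1,\dots,w_N)$. Let $H$ be an invertible symmetric matrix over $K$, and let $V,F\in K[[w]]$, with $V$ vanishing to order at least $3$. Then the series
$$
\mathbb E(F)=\Bigl[\exp\Bigl(-\frac\hbar2\sum(H^{-1})_{ij}\partial_{w_i}\partial_{w_j}\Bigr)\bigl(e^{V/\hbar}F\bigr)\Bigr]_{w=0}\in(K\otimes\Q)[[\hbar]]
$$
belongs to $K[[\hbar]]$.
\end{lemma}

\begin{proof}
We may assume that $K$ is local. The formula is invariant under linear substitutions and $2$ is invertible, so we may assume that $H$ is diagonal. Write $V=\sum_{|\beta|\geq3}V_\beta w^\beta$. Then
$$
e^{V/\hbar}=\sum_{(k_\beta)}\prod_\beta\frac{(V_\beta w^\beta/\hbar)^{k_\beta}}{k_\beta!}.
$$
Applying the exponential operator to a monomial $w^\mu$ and evaluating at $0$ gives zero unless all the $\mu_i$ are even. In that case it gives
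$$
\prod_i(\mu_i-1)!!\,(-\hbar/H_{ii})^{\mu_i/2}.
$$
In the terms which occur, $\mu_i\geq\sum_\beta k_\beta\beta_i$ for all $i$. The exponent $|\mu|/2-\sum k_\beta$ of $\hbar$ is then at least $|\mu|/6$, so each coefficient of $\mathbb E(F)$ is a finite sum. It remains to show that
$$
\frac{\prod_i(\mu_i-1)!!}{\prod_\beta k_\beta!}\in\Z[1/2].
$$

Let $q>1$ be a power of an odd prime $p$. The number of multiples of $q$ among $1,3,\dots,\mu_i-1$ is at least
$$
\tfrac12\lfloor\mu_i/q\rfloor\geq\tfrac12\sum_\beta\beta_i\lfloor k_\beta/q\rfloor .
$$
Sum over $i$ and use $|\beta|\geq2$. We find that at least $\sum_\beta\lfloor k_\beta/q\rfloor$ factors of the numerator are divisible by $q$. Summing over the powers $q$ of $p$, the $p$-adic valuation of the numerator is at least that of the denominator.
\end{proof}

\begin{proposition}\label{pr:comp}
Let $R$ be torsion-free, and suppose that $g$, $g'$ and $gg'$ lie in $\Omega(R)$. Then $\Phi^\circ_g\Phi^\circ_{g'}=\ad(P)\,\Phi^\circ_{gg'}$ for some $P\in\E_1(R)$.
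\end{proposition}

\begin{proof}
Let $\psi,\psi',\psi''$ be the phases of $g,g',gg'$. Put $\zeta=gg'\xi$, $\bar y=gx$ and $\bar\eta=g\xi$. We regard all elements of $\sO(R)$ as functions of the coordinate system $(x,\zeta)$. With new variables $y,\eta$, set
$$
\Psi=\psi(x,\eta)-\langle y,\eta\rangle+\psi'(y,\zeta),
$$
expanded in Taylor series at $(y,\eta)=(\bar y,\bar\eta)$.

\emph{First step: the critical point.} By~\eqref{eq:gen}, at $(\bar y,\bar\eta)$ we have
\begin{equation}\label{eq:crit}
\Psi_y=0,\qquad\Psi_\eta=0,\qquad\Psi=\psi''(x,\zeta),\qquad\Psi_\zeta=\psi''_\zeta .
\end{equation}
Let $\Delta\in\sO_0(R)$ be the determinant of the Hessian of $\Psi$ in $(y,\eta)$ at this point. The Jacobian matrix of $(\Psi_\zeta,\Psi_y,\Psi_\eta)$ with respect to $(x,y,\eta)$ is
$$
\begin{pmatrix}0&\psi'_{\zeta y}&0\\0&\psi'_{yy}&-1\\ \psi_{\eta x}&-1&\psi_{\eta\eta}\end{pmatrix}.
$$
Differentiating~\eqref{eq:crit} in $x$ shows that column operations make it block triangular, with diagonal blocks $\psi''_{\zeta x}$ and the Hessian. Hence
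\begin{equation}\label{eq:det}
\delta_\psi(x,\bar\eta)\,\delta_{\psi'}(\bar y,\zeta)=\pm\,\delta_{\psi''}(x,\zeta)\,\Delta .
\end{equation}
In particular $\Delta$ is a unit.

\emph{Second step: the integral.} Put $K=\sO_0(R)$, $\hbar=\zeta_0^{-1}$ and $w=(y-\bar y,\hbar(\eta-\bar\eta))$. Taylor coefficients are divided derivatives, so by homogeneity
$$
\Psi=\psi''+\hbar^{-1}\bigl(\tfrac12\langle Hw,w\rangle+V(w)\bigr),
$$
with $H$ and $V$ as in Lemma~\ref{le:Wick} and $\det H=\Delta$. For $F\in K[[w]]((\hbar))$ set
$$
I(F)=\bigl(\Delta/\Delta(0)\bigr)^{-1/2}\,\mathbb E(F).
$$
By Lemma~\ref{le:Wick}, $I(F)$ is a symbol in $(x,\zeta)$ with coefficients in $R$.

Up to a constant factor, $I(F)$ is the formal stationary phase expansion of $e^{-\psi''}\int Fe^\Psi dy\,d\eta$. It therefore obeys the rules of integration by parts and of differentiation under the integral sign, which are formal identities over $\Q$:
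\begin{equation}\label{eq:rules}
I\bigl(DF+(D\Psi)F\bigr)=
\begin{cases}0&\text{for }D=\partial_{y_i},\ \partial_{\eta_i},\\
(D+D\psi'')\,I(F)&\text{for }D=\partial_{x_i},\ \partial_{\zeta_i}.\end{cases}
\end{equation}
Define a pairing $\shm_\psi\times\shm_{\psi'}\to\shm_{\psi''}$ by $b*b'=I\bigl(b(x,\eta)\,b'(y,\zeta)\bigr)$. Each homogeneous component of $b*b'$ involves finitely many derivatives of finitely many components of $b$ and $b'$, so the pairing is continuous. By~\eqref{eq:bimod} and~\eqref{eq:rules}, the identities
\begin{gather*}
(b\cdot A)*b'=b*(A\cdot b'),\\
(A\cdot b)*b'=A\cdot(b*b'),\qquad b*(b'\cdot A)=(b*b')\cdot A
\end{gather*}
hold for $A=x_i$ and $A=\xi_i$. By density they hold for all $A\in\E(R)$.

\emph{Third step: conclusion.} Let $b=a_\psi*a_{\psi'}\in F_0$. By~\eqref{eq:det}, the square of $\sigma(b)/a_{\psi''}$ is an invertible constant. As $2$ is invertible, $\sigma(b)/a_{\psi''}$ is itself a constant $r\in R^\times$. Thus $b=rP\cdot a_{\psi''}$ with $P\in\E_1(R)$. Finally, by~\eqref{eq:Phi},
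$$
\Phi^\circ_g\Phi^\circ_{g'}(A)\cdot b=b\cdot A=P\,\Phi^\circ_{gg'}(A)\,P^{-1}\cdot b ,
$$
and $b$ is a free generator of the left module $\shm_{\psi''}$.
\end{proof}

\subsection{The universal cocycle}

Call a quantized contact transformation \emph{geometric} if, after a faithfully flat extension, it becomes a product of factors $\Phi_g^\circ$ with $g\in\Omega$ and $\ad(P)$ with $P\in\E_1$. This property is stable under products and under ring morphisms.

\begin{theorem}\label{th:cocycle}
One can attach to each $g\in G(R)$ a geometric transformation $\Phi_g$ above $g$, and to each pair $g,h\in G(R)$ an operator $P_{g,h}\in\E_1(R)$, naturally in the ring $R$, so that
\begin{equation}\label{eq:cocycle}
\Phi_g\Phi_h=\ad(P_{g,h})\,\Phi_{gh},\qquad P_{g,h}P_{gh,k}=\Phi_g(P_{h,k})P_{g,hk}.
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] $P_{1,g}=P_{g,1}=1$, and for translations $t,t'$ one has $\Phi_t=\Phi_t^\circ$ and $P_{t,t'}=1$.
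\item[(b)] For $g\in\Omega(R)$ one has $\Phi_g=\ad(Q_g)\Phi_g^\circ$, where $Q_g\in\E_1(R)$ is natural in $R$ and $Q_1=1$.
\end{itemize}
\end{theorem}

\begin{proof}
In the first two steps $R$ is torsion-free, and so are all its flat extensions.

\emph{First step: a geometric transformation $\Phi$ above the identity is $\ad(P)$ for a unique $P\in\E_1(R)$.} Uniqueness follows from~\eqref{eq:center}. By uniqueness and descent, existence may be checked after a faithfully flat extension. Write $\equiv$ for equality modulo the normal subgroup $\ad(\E_1)$. We may assume that $\Phi\equiv\Phi^\circ_{g_1}\cdots\Phi^\circ_{g_r}$ with $g_1\cdots g_r=1$. By Lemma~\ref{le:generic}, we may also assume that there is $h\in\Omega$ such that all the products $g_i\cdots g_rh$ lie in $\Omega$. Applying Proposition~\ref{pr:comp} $r$ times gives
$$
\Phi\,\Phi_h^\circ\equiv\Phi^\circ_{g_1\cdots g_rh}=\Phi^\circ_h .
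$$

\emph{Second step: there is a geometric transformation above every $g\in G(R)$.} Over a faithfully flat extension $R'$, take $\Phi'=\Phi^\circ_{gh}\Phi^\circ_{h^{-1}}$, with $h$ as in Lemma~\ref{le:generic}. The same applies to $g^{-1}$. So the first step shows that inverses of geometric transformations are geometric, and that two geometric transformations above $g$ differ by $\ad(P)$ for a unique $P$.

In particular, the two images of $\Phi'$ over $R'\otimes_RR'$ differ by $\ad(P)$, where $P$ is a $1$-cocycle for $R\to R'$ with values in $\E_1$. Suppose that $P\in1+F_{-k}$. Then $\sigma(P-1)$ is a cocycle with values in $\sO_{-k}$, which is a product of copies of the additive group. By faithfully flat descent it is a coboundary. Composing $\Phi'$ with $\ad(1+A)$, for a suitable $A\in F_{-k}$, we get $P\in1+F_{-k-1}$. These corrections converge, and the corrected $\Phi'$ descends to $R$.

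\emph{Third step.} By Lemma~\ref{le:generic}~(ii), the second step applies to the universal element of $G_0(B)$. This defines $\Phi_{g_0}$ for $g_0\in G_0(R)$ and every ring $R$. Composing with an element of $\ad\E_1(\Z[1/2])$, we may assume that $\Phi_1$ is the identity. For $g=g_0t_c$, put $\Phi_g=\Phi_{g_0}\Phi^\circ_{t_c}$.

The first step defines $P_{g,h}$ for the universal pair over the torsion-free ring $B_N\otimes B_N$. By uniqueness these operators are compatible as $N$ varies, so by~\eqref{eq:ind} they define $P_{g,h}$ over every ring. One defines $Q_g$ in the same way, over a localization of $B_N$. In each of the remaining identities between elements of $\E_1$, both sides have the same image under $\ad$. These identities therefore hold over the universal rings, and hence in general.
\end{proof}

It will be convenient to encode~\eqref{eq:cocycle} in the crossed product
$$
\shc(R)=\bigoplus_{g\in G(R)}\shc_g(R),\qquad\shc_g(R)=\E(R)\,e_g ,
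$$
with the rules $e_gA=\Phi_g(A)e_g$ and $e_ge_h=P_{g,h}e_{gh}$. This is an associative filtered algebra, graded by $G(R)$ and natural in $R$. We say that the elements of $\shc_g(R)$ have \emph{type} $g$.

\section{Microdifferential algebroids on contact schemes}\label{se:alg}

We now transport the cocycle of Theorem~\ref{th:cocycle} to an arbitrary contact scheme. For algebroid stacks and their filtrations we refer to~\cite{Kon} and~\cite[Section 4]{Pol}.

\subsection{Existence}

\begin{definition}
A quantization algebra on a contact $S$-scheme $Y$ is a sheaf $\sha$ of filtered $\O_S$-algebras with an isomorphism of graded Poisson algebras $\Gr\sha\simeq\O_Y^{hom}$. We require that, locally, this isomorphism lifts to an identification of $\sha$ with the sheaf $\bigcup_m\prod_{j\leq m}\shl^{\otimes j}$ of formal symbols, in which the product is given by bidifferential operators.

A quantization algebroid is a filtered $\O_S$-linear stack, with an equivalence between its graded and $(\O_Y^{hom})^+$, which is locally of the form $\sha^+$ for a quantization algebra $\sha$.
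\end{definition}

Thus a morphism of order $m$ in a quantization algebroid has a symbol in $\shl^{\otimes m}$. On the standard contact scheme, formula~\eqref{eq:Leibniz} defines a quantization algebra $\E$.

\begin{theorem}\label{th:main}
Let $S$ be any scheme on which $2$ is invertible. Every contact $S$-scheme $Y$ carries a quantization algebroid $\stke_Y$, with the following properties.
\begin{itemize}
\item[(i)] A morphism of contact schemes $\chi\colon Y'/S'\to Y/S$ induces a filtered functor $\chi^*\colon\chi^{-1}\stke_Y\to\stke_{Y'}$, compatibly with symbols and with composition.
\item[(ii)] On the standard contact scheme, $\stke_Y\approx\E^+$.
\item[(iii)] Applied to a complex contact manifold, the same construction gives the formal version of Kashiwara's algebroid.
\end{itemize}
\end{theorem}

\begin{proof}
Let $U=\Spec R$ be small. Let $R_k$ be the ring of the formal completion of $U\times_S\dots\times_SU$ ($k+1$ factors) along the diagonal. We evaluate $G$ and $F_m\E$ on $R_k$ by taking projective limits over the infinitesimal neighborhoods. The projections give points $z_0,\dots,z_k$ of $U$, all with the same completed algebra $\widehat\O_{z_i}$. Subscripts $i$, $ij$, \dots\ will denote pull-back along $z_i$, $(z_i,z_j)$, \dots

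Let $J^k_m$ be the degree $m$ part of this completed algebra. Its elements are the sections $s(z_0,\dots,z_k;z)$, on the formal neighborhood of the diagonal of $U^{k+2}$, of the pull-back of $\shl^{\otimes m}$ from the last factor. The \v Cech--Alexander complex
\begin{equation}\label{eq:CA}
0\to\shl^{\otimes m}(U)\to J^0_m\xrightarrow{d}J^1_m\xrightarrow{d}J^2_m\xrightarrow{d}\cdots
\end{equation}
is exact. Indeed, $s\mapsto s(z,z_0,\dots,z_{k-1};z)$ is a contracting homotopy.

\emph{First step: definition.} Let $\stke(U)$ be the following category. An object is a pair $L=(f,\gamma)$, where $f$ is a frame at the tautological point of $U$, and
$$
\gamma\in\E_1(R_1)\,e_{f_0^{-1}f_1},\qquad\gamma_{01}\gamma_{12}=\gamma_{02}.
$$
For $L'=(f',\gamma')$ we set
$$
\Hom(L',L)=\{A\in\shc_{f^{-1}f'}(R)\ ;\ \gamma A_1=A_0\gamma'\}.
$$
Composition is the product of $\shc(R)$.

Given two frames $f,f'$ and an element $A=A'e_{f^{-1}f'}$ of order $m$, define its symbol by $\sigma(A)=f(\sigma(A'))$. Symbols are multiplicative, because $\Gr\Phi_g=g$ and $P_{g,h}\in\E_1$. The symbol of $\gamma$ is $1$.

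\emph{Second step: every frame $f$ underlies an object.} Start with $\gamma=e_{f_0^{-1}f_1}$. Suppose that $C=\gamma_{01}\gamma_{12}-\gamma_{02}$ has order at most $-k$; this holds initially with $k=1$. The identity
$$
C_{012}\gamma_{23}+C_{023}=\gamma_{01}C_{123}+C_{013}
$$
shows that $\sigma(C)\in J^2_{-k}$ is a cocycle. By~\eqref{eq:CA} it equals $ds$ for some $s\in J^1_{-k}$. Subtracting from $\gamma$ an element of order $-k$ with symbol $s$ lowers the order of $C$. In the limit $C=0$. By Proposition~\ref{pr:Darboux}, $\stke(U)$ is therefore non-empty.

\emph{Third step: the symbol identifies $\Gr_m\Hom(L',L)$ with $\shl^{\otimes m}(U)$.} For $A\in\shc_{f^{-1}f'}(R)$ of order $m$, put $C=\gamma A_1-A_0\gamma'$. Its symbol of order $m$ is $d\sigma(A)$. So the symbol of a morphism lies in $\shl^{\otimes m}(U)$.

Conversely, suppose that $\sigma(A)\in\shl^{\otimes m}(U)$. Then $C$ has order at most $j$ for some $j<m$. The identity $\gamma_{01}C_{12}+C_{01}\gamma'_{12}=C_{02}$ shows that $\sigma(C)\in J^1_j$ is a cocycle. By~\eqref{eq:CA}, changing $A$ by a term of order $j$ lowers the order of $C$. In the limit we get a morphism with the prescribed symbol.

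Each $F_m\Hom(L',L)$ is complete, and is a sheaf on the affine open subsets of $U$. Any two objects are joined by a morphism of symbol $1$, which is invertible. Since frames preserve Poisson brackets, the commutator of $\End(L)$ induces the bracket of $\O_Y^{hom}$. Let $\stke_Y$ be the stack associated with $U\mapsto\stke(U)$. It is an algebroid with graded $(\O_Y^{hom})^+$.

\emph{Fourth step: the product is bidifferential.} Let $f$ be centered, and let $\epsilon$ denote evaluation of total symbols at $x=u=0$. By the third step, $\epsilon\colon\End(L)\to R((\tau^{-1}))$ is a filtered isomorphism. Consider the continuous $R$-linear map
$$
\Lambda\colon\E(R)\to R_1((\tau^{-1})),\qquad A\mapsto\epsilon(\gamma^{-1}A_0\gamma).
$$
Its graded is the isomorphism given by $f$, so $\Lambda$ has a continuous inverse. For $A\in\End(L)$, the element $\Lambda(A)=\epsilon(A)_1$ is the infinite jet of $\epsilon(A)$. Hence each coefficient of $A$ is obtained from $\epsilon(A)$ by differential operators. By~\eqref{eq:Leibniz}, $\epsilon(AA')$ is then bidifferential in $\epsilon(A)$ and $\epsilon(A')$. For the same reason, an isomorphism between two such objects acts on these total symbols by differential operators.

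\emph{Fifth step: the properties.} (i) Let $\chi$ map a small $U'$ into $U$, and let $z$ be the tautological point of $U'$. Then $\chi$ induces an isomorphism $\chi^\sharp\colon\widehat\O_{\chi z}\to\widehat\O_z$. We set
\begin{equation}\label{eq:pull}
\chi^*(f,\gamma)=(\chi^\sharp f_{\chi z},\,\gamma_{\chi z_0,\chi z_1}),\qquad\chi^*A=A_{\chi z}.
\end{equation}
This is strictly compatible with composition.

(ii) On the standard scheme, the inverse of the substitution~\eqref{eq:transl} is a frame $f$ at the point $c$. Then $f_0^{-1}f_1$ is a translation. By Theorem~\ref{th:cocycle}~(a), the pair $L=(f,e_{f_0^{-1}f_1})$ is an object. Substitution in total symbols gives an algebra morphism $\E\to\End(L)$, which is an isomorphism by the third step.

(iii) On a complex manifold we use holomorphic functions on $U$ and on the infinitesimal neighborhoods of the diagonals. By (ii), each Darboux chart gives an object with endomorphism algebra $\E$. By Lemma~\ref{le:transport}~(i), geometric transformations preserve subprincipal symbols. Hence so do the transition isomorphisms induced by morphisms of symbol $1$.

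Kashiwara's transition isomorphisms~\cite{Kas} commute with the formal adjoint on half-forms, so they also preserve subprincipal symbols. By the formal case of~\cite[Lemma 3.5]{Pol}, the two kinds of transition isomorphism differ by $\ad(P)$ for a unique $P\in\E_1$. By this uniqueness, these operators $P$ define an equivalence between the two algebroids.
\end{proof}

\subsection{Algebras and star products}

The cohomological criterion of~\cite[Theorem 5.3]{Pol} now has a counterpart over any base.

\begin{corollary}\label{co:algebra}
Let $Y$ be a separated contact scheme such that $H^2(Y;\shl^{\otimes m})=0$ for all $m<0$. Then $\stke_Y\approx\sha^+$ for a quantization algebra $\sha$. In particular, every affine contact scheme has a quantization algebra.
\end{corollary}

\begin{proof}
Cover $Y$ by small open subsets; their intersections are small. Choose objects $L_i$ and isomorphisms $A_{ij}\colon L_j\to L_i$ of symbol $1$. If all the $A_{ij}A_{jk}-A_{ik}$ have order at most $m<0$, their symbols form a \v Cech cocycle with values in $\shl^{\otimes m}$. It is a coboundary, so we can lower the order by correcting the $A_{ij}$ in order $m$. In the limit the $L_i$ glue.
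\end{proof}

\begin{example}
Let $Y$ be the adjoint variety of a split simple group of rank at least $2$, over $\Z[1/6]$. The Levi form is given by Chevalley structure constants, which are invertible, so $Y$ is a contact scheme. Kempf's vanishing theorem and Serre duality give $H^i(Y;\shl^{\otimes m})=0$ for $i=1,2$ and all $m$. So the global sections of $\sha$ form a filtered $\Z[1/6]$-algebra with graded $\bigoplus_mH^0(Y;\shl^{\otimes m})$. This quantizes the minimal nilpotent orbit in all characteristics other than $2$ and $3$ at once.
\end{example}

\begin{theorem}\label{th:sympl}
Let $S$ be a scheme on which $2$ is invertible. Let $X$ be a smooth $S$-scheme with a relative $1$-form $\theta$ such that $d\theta$ is symplectic. Then $X$ carries an $\O_S[[\hbar]]$-linear algebroid which is locally given by a star product for $d\theta$. It is functorial for base change and for \'etale morphisms preserving $\theta$.

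If $S=\Spec K$ and $X=\Spec R$, there is an associative $K[[\hbar]]$-bilinear product on $R[[\hbar]]$, with unit $1$ and given by bidifferential operators, such that
$$
a\star b\equiv ab\pmod\hbar,\qquad a\star b-b\star a\equiv\hbar\{a,b\}\pmod{\hbar^2}.
$$
\end{theorem}

\begin{proof}
Give $Y=X\times\mathbb A^1$ the contact form $dt+\theta$. We repeat the construction, keeping everything independent of $x_0$.

Let $G'\subset G$ be the subgroup of those $g$ which fix $\tau$ and for which $gx_0-x_0$, $gx_j$ and $gu_j$ ($j\geq1$) do not involve $x_0$. It contains $\Sp_{2n}$ and the translations. The set $\Omega\cap G'$ corresponds to the phases $\psi$ such that $\psi-\tau x_0$ does not involve $x_0$. So~\eqref{eq:ind} and Lemma~\ref{le:generic} hold for $G'$, with the same proofs.

Let $\shw(R)\subset\E(R)$ be the subalgebra of operators not involving $x_0$. In it $\hbar=\tau^{-1}$ is central. For $g\in\Omega\cap G'$, the elements of $\shm_\psi$ not involving $x_0$ form a $\shw(R)$-bimodule. It is freely generated by $a_\psi$ on each side, and the two actions of $\tau$ on it agree. Hence $\Phi_g^\circ$ preserves $\shw(R)$ and fixes $\tau$.

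In the proof of Proposition~\ref{pr:comp}, if $g,g'\in G'$, then $H$, $V$ and the amplitudes do not involve $x_0$. So $P\in\shw\cap\E_1$. The proof of Theorem~\ref{th:cocycle} therefore applies with $G'$ and $\shw\cap\E_1$ in place of $G$ and $\E_1$. Here we still regard all transformations as automorphisms of $\E(R)$, so that $\ad$ remains injective over torsion-free rings.

Now let $U\subset X$ be affine, lying over an affine open subset of $S$, with a symplectic basis of its tangent bundle. Let $z$ be its tautological point. Consider the frames of $Y$ at $(z,0)$ which preserve $\tau$, send $x_j$ and $u_j$ ($j\geq 1$) to formal functions on $X$, and send $x_0$ to $t$ plus such a function. Any two of them differ by an element of $G'$. They exist by the proof of Proposition~\ref{pr:Darboux}: at each stage $\beta$ involves neither $x_0$ nor $dx_0$, so $h=0$ and the coefficients of $v$ do not involve $x_0$.

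The proof of Theorem~\ref{th:main} applies to these frames, with $F_0\shw$ in place of $\E$ and the complex~\eqref{eq:CA} for $\O_X$. This gives the algebroid.

If $X$ is affine, the proof of Corollary~\ref{co:algebra} gives a global object. By the fourth step, its local identifications with $\O_X[[\hbar]]$ differ by series $1+\hbar D_1+\cdots$, where the $D_k$ are differential operators killing $1$. Such operators form a quasi-coherent sheaf. So this cocycle is a coboundary, order by order, and we get a global star product.
\end{proof}

\begin{remark}
Take $K=\Z_p$ with $p$ odd. Since its coefficients are integral, the star product converges on the $p$-adic completion of $R$ for every value of $\hbar$ with $|\hbar|_p<1$. Note also that Theorem~\ref{th:sympl} applies to every symplectic form which has weight $1$ or $2$ for an action of the multiplicative group, since such a form is exact by the Cartan formula.
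\end{remark}

\subsection{The prime $2$}\label{sse:two}

The algebra $\E$ is defined over $\Z$. Nevertheless, the hypothesis of Theorem~\ref{th:main} is necessary.

\begin{proposition}\label{pr:two}
Over a field of characteristic $2$, no assignment $Y\mapsto\stke_Y$ has properties {\rm(i)} and {\rm(ii)} of Theorem~\ref{th:main}.
\end{proposition}

\begin{proof}
On the standard $\mathbb A^3$, consider the Legendre transformation
$$
s\colon\quad x_0\mapsto x_0+x_1u_1,\quad x_1\mapsto u_1,\quad u_1\mapsto-x_1,\quad\tau\mapsto\tau .
$$
In characteristic $2$ it is a contact involution fixing the origin. Suppose that (i) and (ii) hold, and let $L$ be the standard object. Choose near the origin an isomorphism $s^*L\simeq L$ of symbol $1$. We get a filtered automorphism $\Phi$ of the stalk of $\E$, with $\Gr\Phi=s$ and $\Phi^2\in\ad(\E_1)$. In particular $\Phi^2(x_0)-x_0\in F_{-2}$.

Write $\Phi(x_0)=x_0+x_1u_1+A$, $\Phi(x_1)=u_1+A'$ and $\Phi(u_1)=x_1+A''$, with $A,A',A''\in F_{-1}$. In characteristic $2$ we have $x_1u_1+u_1x_1=\tau^{-1}$ in $\E$. So the symbol of order $-1$ of $\Phi^2(x_0)-x_0$ is
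$$
\tau^{-1}+\sigma(A)+s\,\sigma(A)+x_1\sigma(A')+u_1\sigma(A'').
$$
Its value at the origin is $\tau^{-1}\neq0$, a contradiction.
\end{proof}

\section{Algebroids and liftings}\label{se:crys}

Recall from~\cite[\S3]{BO} that divided powers on an ideal $J$ are \emph{nilpotent} if $J^{[N]}=0$ for some $N$, and that divided powers extend to flat algebras. The basic example is the ideal $(p)$ in the ring $W_m(k)$ of truncated Witt vectors of a perfect field $k$ of odd characteristic $p$.

\subsection{The crystalline property}

Let $J\subset R$ have nilpotent divided powers, and let $G(R,J)$ be the kernel of $G(R)\to G(R/J)$. We first show that this group acts on $\E(R)$ by inner automorphisms, in a coherent way.

\begin{proposition}\label{pr:inner}
There are invertible elements $\lambda_g\in\shc_g(R)$, for $g\in G(R,J)$, which are natural in the divided power ring $(R,J)$ and satisfy
\begin{equation}\label{eq:lambda}
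\lambda_g\lambda_{g'}=\lambda_{gg'},\qquad A\,\lambda_g=\lambda_{hgh^{-1}}A\quad\text{for }h\in G(R),\ A\in\shc_h(R).
\end{equation}
\end{proposition}

\begin{proof}
An element $g\in G(R,J)$ lies in $\Omega(R)$. Its phase is $\psi=\langle x,\xi\rangle+\rho$, where $\rho$ is an arbitrary element of $\sO_1(R)$ with coefficients in $J$. The finite sum $e^\rho=\sum_k\rho^{[k]}$ is an invertible symbol. By~\eqref{eq:bimod}, the map $b\mapsto be^\rho$ is a bimodule isomorphism $\shm_\psi\to\E(R)$.

Let $a$ be the square root of $\delta_\psi$ congruent to $1$ modulo $J$. It is a constant multiple of $a_\psi$. The operator $U_g=ae^\rho$ is congruent to $1$, hence invertible, and~\eqref{eq:Phi} gives $\Phi_g^\circ=\ad(U_g)$. By Theorem~\ref{th:cocycle}~(b), the element
$$
\lambda_g=(Q_gU_g)^{-1}e_g
$$
commutes with $\E(R)$.

It remains to prove that $\lambda_g\lambda_{g'}=\lambda_{gg'}$ and $e_h\lambda_ge_h^{-1}=\lambda_{hgh^{-1}}$. Every triple $(g,g',h)$ comes from a truncated divided power polynomial algebra over some $B_N$, whose variables are the coefficients of $\rho$ and $\rho'$. This algebra is torsion-free. So we may assume that $R$ is a $\Q$-algebra.

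Let $\mathfrak l$ be the set of $A\in F_1$ with coefficients in $J$ and with $\sigma'(A)=0$. By~\eqref{eq:sub} it is a nilpotent Lie algebra, so $\exp\mathfrak l$ is a subgroup of $\E(R)^\times$. It has the following properties.
\begin{itemize}
\item It contains every element of $\E_1(R)$ congruent to $1$ modulo $J$.
\item It is stable under every $\Phi_h$, by Lemma~\ref{le:transport}~(i).
\item It meets the center of $\E(R)$ trivially, by~\eqref{eq:center} and because $\mathfrak l\cap R=0$.
\item It contains $U_g$.
\end{itemize}
To see the last point, let $U(s)$ be the operator attached to the phase $\langle x,\xi\rangle+s\rho$ over $R[s]$. By Lemma~\ref{le:transport}~(ii) with $D=\partial_s$, the operator $(\partial_sU)U^{-1}$ takes values in $\mathfrak l$. As $U(0)=1$, the Magnus expansion, which is finite here, gives $\log U(1)\in\mathfrak l$.

It follows that $\lambda_g$ is the only element of $(\exp\mathfrak l)\,e_g$ which commutes with $\E(R)$. The elements $\lambda_g\lambda_{g'}$ and $e_h\lambda_ge_h^{-1}$ satisfy this characterization for $gg'$ and for $hgh^{-1}$ respectively.
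\end{proof}

\begin{theorem}\label{th:crystal}
Let $S_0\subset S$ be defined by an ideal $J$ with nilpotent divided powers, and let $Y_0$ be a contact $S_0$-scheme. There is a canonical $\O_S$-linear algebroid $\stke_{Y_0/S}$ on $Y_0$, together with an equivalence
$$
\stke_{Y_0/S}|_{V_0}\approx\stke_V
$$
for every open subset $V_0\subset Y_0$ and every contact $S$-scheme $V$ lifting $V_0$.

In particular, the algebroids of any two liftings of $Y_0$ are canonically equivalent as unfiltered stacks.
\end{theorem}

\begin{proof}
\emph{First step: local liftings.} Let $U_0\subset Y_0$ be small. The smooth affine scheme $U_0$ and its contact form lift to $S$, and any lifting is contact and small.

Any two liftings are isomorphic. By induction on the powers of $J$, it is enough to compare two forms $\alpha$ and $\alpha+\beta$ on the same scheme, where $\beta$ has coefficients in a square-zero ideal of the base. Write $\beta=h\alpha+i_vd\alpha$ with $i_v\alpha=0$. Then the automorphism $1+v$ carries $(1+h)\alpha$ to $\alpha+\beta$.

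\emph{Second step: comparison of isomorphisms.} Let $\chi,\chi'\colon V'\to V$ be two isomorphisms of liftings of $U_0$, and let $L=(f,\gamma)\in\stke(V)$. Let $z$ be the tautological point of $V'=\Spec R$. The points $\chi z$ and $\chi'z$ agree modulo $JR$, so $\gamma_{\chi z,\chi'z}\in\shc(R)$ is defined. Its type lies in $G(R,JR)$. By~\eqref{eq:pull}, so does the type prescribed for morphisms $\chi'^*L\to\chi^*L$. Hence there is a unique $g\in G(R,JR)$ such that
$$
\vartheta_{\chi,\chi'}=\gamma_{\chi z,\chi'z}\,\lambda_g
$$
has the prescribed type. We claim that:
\begin{itemize}
\item[(1)] $\vartheta_{\chi,\chi'}$ is a morphism $\chi'^*L\to\chi^*L$;
\item[(2)] it is functorial in $L$;
\item[(3)] $\vartheta_{\chi,\chi'}\vartheta_{\chi',\chi''}=\vartheta_{\chi,\chi''}$;
\item[(4)] it is compatible with composing $\chi$ and $\chi'$, on either side, with a third isomorphism of liftings.
\end{itemize}

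Each claim is an equality between two products of the same type, over a ring flat over $S$. By~\eqref{eq:lambda}, all the factors $\lambda$ in a product can be moved to the right and merged into one. So it is enough to check each equality with these factors deleted: the two remaining factors $\lambda$ then have the same type, and coincide.

With the factors $\lambda$ deleted, (1) reads
$$
\gamma_{\chi z_0,\chi z_1}\gamma_{\chi z_1,\chi'z_1}=\gamma_{\chi z_0,\chi'z_0}\gamma_{\chi'z_0,\chi'z_1}.
$$
This and (3) follow from the cocycle condition on $\gamma$. Claim (2) becomes the equation $\gamma A_1=A_0\gamma'$ evaluated at $(\chi z,\chi'z)$. Claim (4) becomes a tautology, by~\eqref{eq:pull}.

\emph{Third step: gluing.} Attach to $U_0$ the following category. Its objects are the pairs $(V,L)$, with $V$ a lifting of $U_0$ and $L\in\stke(V)$. A morphism $(V',L')\to(V,L)$ is a family of morphisms $A_\chi\colon L'\to\chi^*L$, indexed by the isomorphisms of liftings $\chi\colon V'\to V$, such that $A_\chi=\vartheta_{\chi,\chi'}A_{\chi'}$.

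By (3), any one member of such a family can be chosen freely and determines the others. By (2) and (4), composition is well defined. These categories restrict to smaller affine open subsets, and we let $\stke_{Y_0/S}$ be the associated stack. For a fixed lifting $V$, the functor $L\mapsto(V,L)$ is fully faithful, and it is essentially surjective by the first step.
\end{proof}

\begin{corollary}
Let $Y_0$ be a contact variety over a perfect field $k$ of odd characteristic. Then $\stke_{Y_0}$ has canonical liftings to algebroids over the rings $W_m(k)$, compatible as $m$ varies. No lifting of $Y_0$ is required.
\end{corollary}

Thus a lifting of $Y_0$, when it exists, provides a filtration on an algebroid which does not depend on it. This parallels the Hodge filtration on crystalline cohomology.

\subsection{The case of characteristic $p$}

We finally describe the algebroid which is being lifted. The following is the contact analogue of the Frobenius-constancy of~\cite{BK08}.

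Let $S$ have odd characteristic $p$. Denote by $\shz_Y$ the sheaf of formal symbols whose components lie in the $\O_S$-subalgebra of $\O_Y^{hom}$ generated by $p$-th powers.

\begin{proposition}
The algebroid $\stke_Y$ is canonically $\shz_Y$-linear. Its local endomorphism algebras are Azumaya algebras of rank $p^{2n+2}$ over $\shz_Y$.
\end{proposition}

\begin{proof}
Let $R$ have characteristic $p$. Elements of $Z(R)=R[[x^p,u^p]]((\tau^{-p}))$ are central in $\E(R)$, and act by multiplication of symbols. Since $\partial_{x_i}^p=\partial_{\xi_i}^p=0$, Jacobson's formula gives
$$
(\psi_{x_i}+\partial_{x_i})^p=\psi_{x_i}^p,\qquad(\psi_{\xi_i}+\partial_{\xi_i})^p=\psi_{\xi_i}^p .
$$
So $F\in Z(R)$ acts on $\shm_\psi$ by $F(x,\psi_x)$ on the left and by $F(\psi_\xi,\xi)$ on the right. This means that $\Phi_g^\circ(F)=gF$. Since $\Phi_g$ is geometric, $\Phi_g(F)=gF$ for every $g\in G(R)$. Hence, for a section $s$ of $\shz_Y$, the elements $f^{-1}(s)$ are endomorphisms of the objects $(f,\gamma)$ which commute with all morphisms.

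Let $\sha$ be a local endomorphism algebra. Locally $\O_Y^{hom}$ has a homogeneous basis of $p^{2n+2}$ elements over $\Gr\shz_Y$. By completeness, $\sha$ is locally free of that rank over $\shz_Y$. The image of
$$
\sha\otimes_{\shz_Y}\sha^{\mathrm{op}}\to\mathcal End_{\shz_Y}(\sha)
$$
contains left multiplications and commutators. Their symbols are the multiplications and the Hamiltonian vector fields. The latter span all derivations, so together they generate the algebra of $\Gr\shz_Y$-linear endomorphisms of $\O_Y^{hom}$. Thus the image locally contains a basis of the target. A surjection between free modules of the same finite rank is an isomorphism.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} T. Abe, \emph{Rings of microdifferential operators for arithmetic $\mathcal D$-modules}, Bull. Soc. Math. France \textbf{143} (2015), 35--107.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

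\bibitem{BK04} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004), 559--592.

\bibitem{BK08} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. \textbf{21} (2008), 409--438.

\bibitem{BKMV} E. Bogdanova, D. Kubrak, J. Mundinger and V. Vologodsky, \emph{The canonical global quantization of symplectic varieties in characteristic $p$}, arXiv:2211.17261.

\bibitem{BdM} L. Boutet de Monvel, \emph{Complex star algebras}, Math. Phys. Anal. Geom. \textbf{2} (1999), 113--139.

\bibitem{DL} M. De Wilde and P. Lecomte, \emph{Existence of star-products and of formal deformations of the Poisson Lie algebra of arbitrary symplectic manifolds}, Lett. Math. Phys. \textbf{7} (1983), 487--496.

\bibitem{Fed} B. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. \textbf{40} (1994), 213--238.

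\bibitem{Gro} A. Grothendieck, \emph{Crystals and the de Rham cohomology of schemes}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 306--358.

\bibitem{Hor} L. H\"ormander, \emph{Fourier integral operators. I}, Acta Math. \textbf{127} (1971), 79--183.

\bibitem{Kas} M. Kashiwara, \emph{Quantization of contact manifolds}, Publ. Res. Inst. Math. Sci. \textbf{32} (1996), 1--7.

\bibitem{Kon} M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. \textbf{56} (2001), 271--294.

\bibitem{NT} R. Nest and B. Tsygan, \emph{Remarks on modules over deformation quantization algebras}, Mosc. Math. J. \textbf{4} (2004), 911--940.

\bibitem{Pol} P. Polesello, \emph{On quantizations of complex contact manifolds}, arXiv:1211.4820.

\bibitem{PS} P. Polesello and P. Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004), no.~49, 2637--2664.

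\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lecture Notes in Math. \textbf{287}, Springer, 1973, 265--529.

\bibitem{SS} A. Schwarz and I. Shapiro, \emph{Twisted de Rham cohomology, homological definition of the integral and ``Physics over a ring''}, Nuclear Phys. B \textbf{809} (2009), 547--560.

\bibitem{Yek} A. Yekutieli, \emph{Twisted deformation quantization of algebraic varieties}, Adv. Math. \textbf{268} (2015), 241--305.

\end{thebibliography}

\end{document}
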